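\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\RInd}{RInd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tp}{top}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
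\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}

\begin{document}

\title{Derived categories of quasireductive supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decompose the derived category of finite-dimensional representations of an arbitrary connected quasireductive supergroup, in any characteristic other than $2$. The decomposition is semiorthogonal, and each piece is parabolically induced from a category generated by finitely many tempered modules over a Levi subgroup. It yields a Langlands classification of the simple modules and a basis of the Grothendieck ring given by a formula of Weyl type. For the periplectic supergroup $P(n)$ and for $GL(m|n)$ we determine all the pieces explicitly.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Grothendieck group of an abelian category records composition factors and forgets extensions. When it has a distinguished basis, one may ask whether the basis comes from a decomposition of the derived category. The model case is a connected reductive group $G$. The Weyl characters form a basis of its Grothendieck ring because the modules $H^0(G/B,\cO(\lambda))$, with $\lambda$ dominant, form a full exceptional collection in the derived category of finite-dimensional representations. This is true in every characteristic, and the simple modules are the socles of these modules (see \cite{CPS,J}).

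For the classical supergroups the Grothendieck rings are known. Sergeev and Veselov \cite{SV} described them in the basic classical case, Im, Reif and Serganova \cite{IRS} in the periplectic case, and Reif \cite{R} in the queer case. The role of the Weyl characters is played by Euler characteristics of bundles on flag supervarieties. They are the main tool in \cite{IRS}. For the general linear, orthosymplectic and queer supergroups, suitable families of them, chosen case by case, span the Grothendieck ring \cite{Se,GS1,Br1}.

The categorical counterpart has been missing. The Euler characteristics are only virtual modules, and the BGG reciprocity which Gruson and Serganova \cite{GS2} proved for them is an identity in the Grothendieck group. The supergroups $GL(m|n)$ and $P(n)$ have highest weight structures given by Kac modules (see \cite{BDE} for $P(n)$). Apart from degenerate cases these modules have superdimension zero, so they do not generate the derived category. Most orthosymplectic supergroups have no Kac modules at all. For a general quasireductive supergroup the simple modules are socles of modules induced from a Borel subgroup \cite{Sh}, but this does not tell us which highest weights occur.

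In this paper we construct such a decomposition for all quasireductive supergroups at once. Let $\kk$ be an algebraically closed field of characteristic $p\neq2$, where $p=0$ is allowed. Let $G$ be \emph{quasireductive}, by which we mean an affine algebraic supergroup whose even part $G_\ev$ is connected and reductive. Write $\cD(G)$ for the bounded derived category of finite-dimensional $G$-modules. Let $X$ be the character lattice of a maximal torus, $W$ the Weyl group, and $\Phi\supseteq\Phi^+$ the roots and the positive roots of $G_\ev$. For $0\ne\beta\in X$ let $m(\beta)$ be the multiplicity of $\beta$ in $\fg_{\bar1}$, and put $n(\beta)=\max\{m(\beta),m(-\beta)\}$. Fix a $W$-invariant positive definite form on $X_{\mathbb R}$ which is rational on $X$, and a $W$-invariant element $\delta\in X_{\mathbb Q}$. One may always take $\delta=0$.

We call a finite-dimensional $G$-module \emph{$\delta$-tempered} if each of its weights $\nu$ satisfies
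\begin{equation}\label{eq:tempered}
|(\nu-\delta,\xi)|\le b(\xi):=\frac14\sum_{\beta\ne0}n(\beta)|(\beta,\xi)|-\frac14\sum_{\alpha\in\Phi}|(\alpha,\xi)|
\qquad\text{for all }\xi\in X_{\mathbb R}.
\end{equation}
A dominant $\gamma\in X_{\mathbb Q}$ defines a parabolic subgroup $Q_\gamma$, whose roots $\alpha$ are those with $(\alpha,\gamma)\le0$, and a Levi subgroup $L_\gamma\subseteq Q_\gamma$. Set
\begin{equation}\label{eq:center}
\delta_\gamma=\delta+\gamma+\frac12\sum_{(\beta,\gamma)>0}n(\beta)\beta-\frac12\sum_{\alpha\in\Phi,\ (\alpha,\gamma)>0}\alpha .
\end{equation}
Let $\cT_\gamma$ be the category of $\delta_\gamma$-tempered $L_\gamma$-modules, and let $\cD_\gamma\subseteq\cD(L_\gamma)$ be the full subcategory of complexes with cohomology in $\cT_\gamma$. Let $\Gamma$ be the set of dominant $\gamma\in X_{\mathbb Q}$ with $\cT_\gamma\ne0$. For $E\in\cD_\gamma$ put
\[
\nabla_\gamma E=\RInd_{Q_\gamma}^G E .
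\]

\begin{theorem}\label{thm:main}
Let $G$ be a quasireductive supergroup. Every bounded subset of $\Gamma$ is finite, every $\cT_\gamma$ has finitely many simple objects, and the following hold.
\begin{enumerate}
\item The functors $\nabla_\gamma:\cD_\gamma\to\cD(G)$, $\gamma\in\Gamma$, give a semiorthogonal decomposition of $\cD(G)$. That is, they are fully faithful, their images generate $\cD(G)$ as a triangulated category, and
\[
\Hom(\nabla_{\gamma'}E',\nabla_\gamma E)=0\quad\text{if }\gamma'\ne\gamma\text{ and }|\gamma'|\le|\gamma|.
\]
\item If $E\in\cT_\gamma$ is simple, then $H^0(\nabla_\gamma E)$ has a simple socle $S(\gamma,E)$. Every simple $G$-module is isomorphic to $S(\gamma,E)$ for exactly one pair $(\gamma,E)$, with $E$ taken up to isomorphism. All the remaining composition factors of $\bigoplus_iH^i(\nabla_\gamma E)$ are of the form $S(\gamma',E')$ with $|\gamma'|<|\gamma|$.
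\item The classes of the $\nabla_\gamma E$ with $E$ simple form a $\ZZ$-basis of the Grothendieck ring of $G$. Their supercharacters are
\begin{equation}\label{eq:weyl}
\sch\nabla_\gamma E=\sum_{w\in W}w\left(\sch E\cdot\frac{\prod_{(\beta,\gamma)>0}(1-e^{-\beta})^{m(\beta)}}{\prod_{\alpha\in\Phi^+}(1-e^{-\alpha})}\right).
\end{equation}
\end{enumerate}
\end{theorem}

If $G$ is purely even and $\delta=0$, then $\Gamma$ consists of the weights $\lambda+\rho$ with $\lambda$ dominant, and we recover the exceptional collection above. In general, (2) has the shape of the Langlands classification \cite{L}, and \eqref{eq:tempered} is an analogue of Casselman's criterion. We also show that the category of $G$-modules is glued from the $\cD_\gamma$ in the same way as a category of perverse sheaves, and that the $S(\gamma,E)$ are the intermediate extensions (Proposition~\ref{prop:glue}).

For the periplectic supergroup we determine every piece. Let $C_a=\kk[c_1,\dots,c_a]$ with $\deg c_i=2i$, and let $R_r=\kk[u_1,\dots,u_r]$ with $\deg u_i=4i$. Define graded algebras
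\[
A_0=\kk,\qquad A_{2r+1}=R_r\times R_r,\qquad
A_{2r}=\begin{pmatrix}R_r&R_rf\\ R_rg&R_r\end{pmatrix}\quad(r\ge1\text{ in the last case}),
\]
where $\deg f=r$, $\deg g=3r$ and $fg=gf=u_r$. We regard a graded algebra $A$ as a dg superalgebra with zero differential, in which the elements of degree $j$ have parity $j$. We write $\Perf A$ for its category of perfect dg supermodules, and $\ell(\kappa)$ for the number of parts of a partition $\kappa$.

\begin{theorem}\label{thm:P}
Let $G=P(n)$, with the standard form on $X=\ZZ^n$ and $\delta=(\frac14,\dots,\frac14)$. Then $\Gamma$ is in bijection with the pairs $(\kappa,\pi)$ such that $\kappa$ is a strict partition, $\pi$ is a partition which is empty if $p=0$, and $k:=n-\ell(\kappa)-2\ell(\pi)\ge0$. If $a_t$ is the multiplicity of $t$ in $\pi$, then
\[
\cD_\gamma\simeq\Perf(A_k\otimes C_{a_1}\otimes C_{a_2}\otimes\cdots).
\]
The simple objects of $\cT_\gamma$ are one-dimensional. Up to parity there are two of them if $k>0$, and one if $k=0$.
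\end{theorem}

Thus $\cD(P(n))$ is generated by the cohomology of explicit line bundles. The same holds for $GL(m|n)$, and line bundles also suffice for $SOSp(m|2n)$. In characteristic zero we obtain an explicit basis of the ring $J_n$ of \cite{IRS}, and the Duflo--Serganova homomorphism sends each basis element to a basis element or to zero. We do not compute the multiplicities in Theorem~\ref{thm:main}(2), and for a general $G$ we do not list the finitely many simple objects of each $\cT_\gamma$.

The idea of the proof is to measure a module by the distance from its $\rho$-shifted weights to a zonotope built from the odd roots. The farthest weights determine $\gamma$ and form a tempered $L_\gamma$-module. This gives an exact functor, and the main step is to show that $\nabla_\gamma$ is a fully faithful right adjoint to it. We bound the weights of $\nabla_\gamma E$ by means of Penkov's filtration \cite{P}, as in \cite[Section 3]{GS1}.

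The use of zonotopes comes from the work of \v Spenko and Van den Bergh \cite{SVdB} on semiorthogonal decompositions of quotient stacks. See \cite{HLS} for the related window categories and \cite{BPT} for more general stacks. If $p=0$ and $[\fg_{\bar1},\fg_{\bar1}]=0$, Koszul duality relates $G$-modules to coherent sheaves on $[\fg_{\bar1}/G_\ev]$, and Theorem~\ref{thm:main}(1) is then a variant of their results. For a nonzero bracket this description is not available, and the simple modules are not known in advance. Nearest-point projections enter the Langlands classification in \cite{C}, and a similar gluing for the nilpotent cone appears in \cite{Be}.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} collects what we need about parabolic subgroups and induction. In Section~\ref{sec:top} we introduce the zonotope and the top level functors, and describe their kernel. In Section~\ref{sec:ind} we compute the top level of an induced complex and prove Theorem~\ref{thm:main}. Theorem~\ref{thm:P} is proved in Section~\ref{sub:proofP}. We return to the Grothendieck ring of $P(n)$ in Section~\ref{sub:ring}, and treat the other classical series in Section~\ref{sub:other}.

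\section{Quasireductive supergroups and their representations}\label{sec:prelim}

\subsection{Supergroups and modules}
Modules are $\ZZ_2$-graded, morphisms are even, and $\Pi$ is the parity shift. For an affine algebraic supergroup $H$, let $\cF(H)$ be the category of finite-dimensional modules and let $\cD(H)=D^b(\cF(H))$. Every module is the union of its finite-dimensional submodules. We may therefore identify $\cD(H)$ with the complexes in the derived category of all modules whose total cohomology is finite-dimensional.

Affine algebraic supergroups are equivalent to Harish-Chandra pairs \cite{M2}. In particular, an $H$-module is a $\ZZ_2$-graded $H_\ev$-module with a compatible action of the Lie superalgebra $\fh$. It follows that
\begin{equation}\label{eq:coind}
\Ind_{H_\ev}^HN=\Hom_{\cU(\fh_{\bar0})}(\cU(\fh),N).
\end{equation}
By the PBW theorem this functor is exact and preserves finite-dimensionality. The formal properties of induction in \cite[I.3, I.4]{J} hold for supergroups with the same proofs. We use Frobenius reciprocity, transitivity, the tensor identity, Shapiro's lemma, and the formula $\RInd_Q^GE=\mathrm R\Gamma(Q,\cO(G)\otimes E)$, where $\mathrm R\Gamma(Q,-)$ is the derived functor of invariants.

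\subsection{Parabolic subgroups}
From now on $G$ is quasireductive. Let $T\subseteq B\subseteq G_\ev$ be the maximal torus and the Borel subgroup with roots $-\Phi^+$. Let $\rho$ be half the sum of the elements of $\Phi^+$.

Fix $\gamma\in X_{\mathbb Q}$, and call $(\nu,\gamma)$ the \emph{level} of a weight $\nu$. The weight spaces of $\fg$ of level $\le0$, $=0$ and $<0$, together with the corresponding subgroups of $G_\ev$, form Harish-Chandra pairs. They define subgroups $Q=Q_\gamma$, $L=L_\gamma$ and $U$, with $Q=U\rtimes L$. The supergroup $L$ is quasireductive. We denote its Weyl group by $W_L$, and regard $L$-modules as $Q$-modules on which $U$ acts trivially.

For a $T$-module $M$, let $M_c$ and $M_{\le c}$ be the sums of the weight spaces of level $c$ and of level at most $c$. An $L$-module is the direct sum of its submodules $M_c$. In a $Q$-module, $M_{\le c}$ is a submodule and the $L$-module $M_c$ is a quotient of it.

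\begin{lemma}\label{lem:hom}
Let $M$ be a bounded complex in $\cF(Q)$ with $M=M_{\le c}$, and let $E$ be a bounded complex in $\cF(L)$ with $E=E_c$. Then the natural map
\[
\Hom_{\cD(L)}(M_c,E)\longrightarrow\Hom_{\cD(Q)}(M,E)
\]
is bijective.
\end{lemma}

\begin{proof}
It suffices to compare $\Ext^i_L(M_c,E)$ and $\Ext^i_Q(M,E)$ for modules $M$ and $E$. Let $N$ be a $Q$-module with all levels $\ge c$. Embed it, as an $L$-module, in an injective $L$-module $J$ with all levels $\ge c$. Then $N$ embeds in the injective $Q$-module $\Ind_L^QJ$, which is $J\otimes\cO(U)$ as a $T$-module. The augmentation ideal of $\cO(U)$ has positive levels. Hence $\Ind_L^QJ$ has all levels $\ge c$, and its part of level $c$ is the injective $L$-module $J_c$.

Iterating, we get an injective resolution $I^\bullet$ of $E$ over $Q$ with all levels $\ge c$, such that $I_c^\bullet$ is an injective resolution of $E$ over $L$. Morphisms preserve levels, and $U$ acts trivially on the quotient $M_c$ of $M$ and on the submodule $I^j_c$ of $I^j$. So $\Hom_Q(M,I^\bullet)=\Hom_L(M_c,I_c^\bullet)$.
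\end{proof}

\subsection{Parabolic induction}
Assume that $\gamma$ is dominant, so that $B\subseteq Q_\ev$. The next lemma is an algebraic form of Penkov's filtration \cite{P} (see also \cite[Section 2]{Br2}). The exterior power $\Lambda^j$ in it has parity $j$.

\begin{lemma}\label{lem:filtration}
Let $E\in\cF(Q)$. The restriction of $\RInd_Q^GE$ to $G_\ev$ has a finite decreasing filtration with graded pieces
\[
\RInd_{Q_\ev}^{G_\ev}\bigl(E\otimes\Lambda^j(\fg_{\bar1}/\fq_{\bar1})^*\bigr),\qquad j\ge0 .
\]
The projection onto the piece $j=0$ commutes with the evaluation maps to $E$. In particular, $\RInd_Q^GE$ lies in $\cD(G)$, and its supercharacter is the right-hand side of \eqref{eq:weyl}.
\end{lemma}

\begin{proof}
Let $\cU_j\subseteq\cU(\fg)$ be spanned by the products $ux_1\cdots x_iv$ with $u\in\cU(\fg_{\bar0})$, $x_1,\dots,x_i\in\fg_{\bar1}$, $i\le j$ and $v\in\cU(\fq)$. Modulo $\cU_{j-1}$, the product $ux_1\cdots x_jv$ is alternating in the $x_s$, and it vanishes if some $x_s$ lies in $\fq_{\bar1}$. The PBW theorem then gives
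\[
\cU_j/\cU_{j-1}\cong\bigl(\cU(\fg_{\bar0})\otimes\Lambda^j(\fg_{\bar1}/\fq_{\bar1})\bigr)\otimes_{\cU(\fq_{\bar0})}\cU(\fq).
\]
Let $N$ be a $G_\ev$-module. In \eqref{eq:coind} for $H=G$, the maps which vanish on $\cU_{j-1}$ form a $Q$-submodule. This filtration of $\Ind_{G_\ev}^GN$ is functorial in $N$, and its quotients are $\Ind_{Q_\ev}^Q(N\otimes\Lambda^j(\fg_{\bar1}/\fq_{\bar1})^*)$.

Take $N=\cO(G_\ev)$, with the action by right translations. Then $\Ind_{G_\ev}^GN=\cO(G)$, and by functoriality the filtration is stable under left translations by $G_\ev$. Now apply $\mathrm R\Gamma(Q,-\otimes E)$. Since $\Ind_{Q_\ev}^Q$ is exact, the tensor identity and Shapiro's lemma identify the graded pieces as stated. The projection onto the piece $j=0$ is given by restricting functions from $G$ to $G_\ev$, so it commutes with evaluation at the identity. The last sentence follows from the projectivity of $G_\ev/Q_\ev$ and Weyl's formula for Euler characteristics \cite[II.5.10]{J}.
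\end{proof}

We write $\conv$ for the convex hull. For dominant $x,y\in X_{\mathbb R}$, a comparison of support functions gives
\begin{equation}\label{eq:conv}
\conv Wx+\conv Wy=\conv W(x+y).
\end{equation}

\begin{lemma}\label{lem:bott}
Let $N$ be a finite-dimensional $Q_\ev$-module, and let $\mu$ be a weight of $R^i\Ind_{Q_\ev}^{G_\ev}N$. Then $\mu+\rho\in\conv W(\lambda+\rho)$ for some weight $\lambda$ of $N$.
\end{lemma}

\begin{proof}
We have $\RInd_{Q_\ev}^{G_\ev}N=\RInd_B^{G_\ev}N$ by Kempf's vanishing theorem, and $N$ is filtered by its weights as a $B$-module. So $\mu$ is a weight of a composition factor of $R^i\Ind_B^{G_\ev}\lambda$ for some weight $\lambda$ of $N$. Let $\mu'$ be the highest weight of this factor. By Bott's theorem if $p=0$, and by Andersen's strong linkage principle \cite[II.6.13]{J} if $p>0$, the dominant $W$-conjugate of $\lambda+\rho$ exceeds $\mu'+\rho$ by a sum of positive roots. Hence $\mu'+\rho\in\conv W(\lambda+\rho)$. Finally $\mu+\rho\in\conv W(\mu'+\rho)$ by \eqref{eq:conv}.
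\end{proof}

\section{Tempered modules and the top level functors}\label{sec:top}

We interpret temperedness geometrically and use this to filter $\cF(G)$. Each step of the filtration turns out to be the kernel of an exact functor on the next one.

\subsection{The zonotope}
Consider the $W$-stable rational polytope
\[
Z=\delta+\sum_{\beta\ne0}\bigl[0,\tfrac12n(\beta)\bigr]\beta .
\]
Each pair $\pm\beta$ contributes the segment $[-\frac12n(\beta),\frac12n(\beta)]\beta$. The support function of $Z$ is
\[
h(\xi)=\max_{z\in Z}(z,\xi)=(\delta,\xi)+\frac14\sum_{\beta\ne0}n(\beta)|(\beta,\xi)| .
\]
For $\xi=\gamma$ the maximum is attained on the face
\begin{equation}\label{eq:face}
F_\gamma=\delta+\frac12\sum_{(\beta,\gamma)>0}n(\beta)\beta+\sum_{(\beta,\gamma)=0}\bigl[0,\tfrac12n(\beta)\bigr]\beta .
\end{equation}
Let $\pr(x)$ be the point of $Z$ nearest to $x$, and put $d(x)=|x-\pr(x)|$. The function $d$ is convex and $W$-invariant. If $x$ is rational, so is $\pr(x)$, since it is the orthogonal projection of $x$ to the affine span of a face.

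\begin{lemma}\label{lem:convex}
Let $x,\gamma\in X_{\mathbb R}$.
\begin{enumerate}
\item We have $x\in\gamma+F_\gamma$ if and only if $x-\pr(x)=\gamma$.
\item If $d(x)\le|\gamma|$, then $(x,\gamma)\le h(\gamma)+|\gamma|^2$, with equality if and only if $x\in\gamma+F_\gamma$.
\item If $x\in\gamma+F_\gamma$, $\alpha\in\Phi$ and $(\alpha,\gamma)>0$, then $(\alpha,x)>0$.
\item Let $x\in\gamma+F_\gamma$ and $\sigma=\sum_{(\beta,\gamma)>0}s(\beta)\beta$, where $0\le s(\beta)\le m(\beta)$ and not all $s(\beta)$ are zero. Then $d(x-\sigma)<|\gamma|$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point $z\in Z$ is nearest to $x$ exactly when $(x-z,z'-z)\le0$ for all $z'\in Z$, that is, when $z\in F_{x-z}$. This is (1). For (2), add the inequalities $(\pr(x),\gamma)\le h(\gamma)$ and $(x-\pr(x),\gamma)\le|\gamma|^2$, and use (1) for the case of equality.

Now let $x=\gamma+z$ with $z\in F_\gamma$. In (3) we have $(s_\alpha z,\gamma)\le(z,\gamma)$, because $Z$ is $W$-stable. This gives $(\alpha,z)\ge0$, and so $(\alpha,x)>0$.

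In (4), subtracting $\sigma$ from a point of \eqref{eq:face} changes the coefficient of $\beta$ to $\frac12n(\beta)-s(\beta)$, which lies in $[-\frac12n(\beta),\frac12n(\beta)]$. Thus $z-\sigma\in Z$ and $d(x-\sigma)\le|\gamma|$. If equality held, then $z-\sigma$ would be the point nearest to $x-\sigma$, and it would lie in $F_\gamma$ by (1). This is impossible, as $(\sigma,\gamma)>0$.
\end{proof}

\begin{lemma}\label{lem:tempered}
Let $\gamma\in X_{\mathbb Q}$ be dominant. A module $E\in\cF(L_\gamma)$ lies in $\cT_\gamma$ if and only if $\nu+\rho\in\gamma+F_\gamma$ for every weight $\nu$ of $E$. The category $\cT_\gamma$ has finitely many simple objects, and every bounded subset of $\Gamma$ is finite.
\end{lemma}

\begin{proof}
We have $\max_w(w\rho,\xi)=\frac14\sum_{\alpha\in\Phi}|(\alpha,\xi)|$. So \eqref{eq:tempered} says that $\nu+w\rho\in Z$ for all $w\in W$. The set of weights of a $G$-module is $W$-stable, and hence the module is $\delta$-tempered if and only if $\nu+\rho\in Z$ for all its weights. Apply this to $L=L_\gamma$ and the $W_L$-invariant element $\delta_\gamma$, and let $\rho_L$ be the analogue of $\rho$ for $L$. By \eqref{eq:center} and \eqref{eq:face}, the zonotope attached to $L$ and $\delta_\gamma$ is $\gamma+F_\gamma-\rho+\rho_L$. This proves the first assertion.

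Only finitely many weights occur in $\cT_\gamma$, and so only finitely many simple $L_\ev$-modules $N$ occur as composition factors. Each simple object of $\cT_\gamma$ embeds in one of the finite-dimensional modules $\Ind_{L_\ev}^LN$, which gives the second assertion. Finally, each $\gamma\in\Gamma$ equals $\nu+\rho-\pr(\nu+\rho)$ for some $\nu\in X$. Since $Z$ is bounded, a bound on $|\gamma|$ leaves finitely many choices of $\nu$.
\end{proof}

\subsection{The top level and its kernel}
For a nonzero finite-dimensional module $M$ over $G$ or $G_\ev$, define
\[
\|M\|=\max\{d(\nu+\rho):\nu\text{ is a weight of }M\}.
\]
This takes finitely many values below any bound. Let $\cF_{\le r}$ and $\cF_{<r}$ be the Serre subcategories of $\cF(G)$ consisting of $0$ and the modules with $\|M\|\le r$ and $\|M\|<r$, respectively. Let $\cD_{\le r}$ and $\cD_{<r}$ consist of the complexes with cohomology in these subcategories. By Lemma~\ref{lem:tempered} we have $\cF_{\le0}=\cT_0$ and $\cD_{\le0}=\cD_0$. The functor $\nabla_0$ is the inclusion of $\cD_0$.

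For $r>0$ let $\Gamma_r=\{\gamma\in\Gamma:|\gamma|=r\}$. For a dominant $\gamma\in X_{\mathbb Q}$ set
\[
c(\gamma)=h(\gamma)+|\gamma|^2-(\rho,\gamma),\qquad \tp_\gamma M=M_{c(\gamma)},
\]
where levels are taken with respect to $\gamma$. The functor $\tp_\gamma:\cF(G)\to\cF(L_\gamma)$ is exact, so it extends to the derived categories. The modules in $\cT_\gamma$ are concentrated in level $c(\gamma)$.

\begin{lemma}\label{lem:kernel}
Let $r>0$ and $M\in\cF_{\le r}$. For every dominant $\gamma\in X_{\mathbb Q}$ with $|\gamma|=r$ we have $M=M_{\le c(\gamma)}$ and $\tp_\gamma M\in\cT_\gamma$. Moreover, $M\in\cF_{<r}$ if and only if $\tp_\gamma M=0$ for all $\gamma\in\Gamma_r$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemmas~\ref{lem:convex}(2) and \ref{lem:tempered}. A weight $\nu$ of $\tp_\gamma M$ satisfies $d(\nu+\rho)=r$, so $\tp_\gamma M=0$ when $M\in\cF_{<r}$.

Conversely, suppose that $d(\nu+\rho)=r$ for a weight $\nu$ of $M$. Choose $w\in W$ such that $\gamma=w(\nu+\rho-\pr(\nu+\rho))$ is dominant. Then $\gamma$ is rational, $|\gamma|=r$ and $w\nu+w\rho\in\gamma+F_\gamma$. Therefore
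\[
(w\nu+\rho,\gamma)\ge(w\nu+w\rho,\gamma)=h(\gamma)+|\gamma|^2 .
\]
The weight $w\nu$ of $M$ thus has level at least $c(\gamma)$, and hence exactly $c(\gamma)$. So $\tp_\gamma M\ne0$, and in particular $\gamma\in\Gamma_r$.
\end{proof}

\begin{proposition}\label{prop:adjoint}
Let $r>0$ and $\gamma\in\Gamma_r$. For $M\in\cD_{\le r}$ and $E\in\cD_\gamma$ there is a natural isomorphism
\[
\Hom_{\cD(G)}(M,\nabla_\gamma E)\cong\Hom_{\cD(L_\gamma)}(\tp_\gamma M,E).
\]
It sends $\varphi$ to the level $c(\gamma)$ part of the composite of $\varphi$ with the evaluation map $\nabla_\gamma E\to E$.
\end{proposition}

\begin{proof}
Put $c=c(\gamma)$. By Frobenius reciprocity, the left-hand side is $\Hom_{\cD(Q_\gamma)}(M,E)$. By Lemma~\ref{lem:kernel}, the inclusion $M_{\le c}\to M$ is a quasi-isomorphism of complexes of $Q_\gamma$-modules. The inclusion $E_c\to E$ is also a quasi-isomorphism. Now apply Lemma~\ref{lem:hom}.
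\end{proof}

\section{Parabolic induction of tempered modules}\label{sec:ind}

To turn Proposition~\ref{prop:adjoint} into an adjunction we need to know that $\nabla_\gamma$ takes values in $\cD_{\le r}$. We prove this first, together with a description of the top level of $\nabla_\gamma E$. Theorem~\ref{thm:main} then follows.

\subsection{The top level of an induced complex}

\begin{proposition}\label{prop:key}
Let $r>0$, $\gamma\in\Gamma_r$ and $E\in\cD_\gamma$. Then:
\begin{enumerate}
\item $\nabla_\gamma E\in\cD_{\le r}$;
\item $\tp_{\gamma'}\nabla_\gamma E=0$ for every $\gamma'\in\Gamma_r$ different from $\gamma$;
\item evaluation induces an isomorphism $\tp_\gamma\nabla_\gamma E\to E$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $E$ is a module in $\cT_\gamma$. All three assertions can be checked after restriction to the even subgroups, so we use Lemma~\ref{lem:filtration}. Write $Q=Q_\gamma$ and $L=L_\gamma$.

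Consider first a piece with $j>0$. The weights of $E\otimes\Lambda^j(\fg_{\bar1}/\fq_{\bar1})^*$ have the form $\lambda=\nu-\sigma$, where $\nu+\rho\in\gamma+F_\gamma$ and $\sigma$ is as in Lemma~\ref{lem:convex}(4). Hence $d(\lambda+\rho)<r$. The set $\{x:d(x)<r\}$ is convex and $W$-stable. By Lemma~\ref{lem:bott}, every weight $\mu$ in the cohomology of this piece therefore satisfies $d(\mu+\rho)<r$. By Lemma~\ref{lem:convex}(2), such a piece is killed by $\tp_{\gamma'}$ for every $\gamma'\in\Gamma_r$, including $\gamma$. It remains to prove the three assertions for the piece $\RInd_{Q_\ev}^{G_\ev}E$.

Let $\mu$ be a weight in the cohomology of this piece. Lemma~\ref{lem:bott} gives $\mu+\rho=v+z$ with $v\in\conv W\gamma$ and $z\in Z$. Thus $d(\mu+\rho)\le|v|\le r$, which proves (1). Suppose that $\mu+\rho\in\gamma'+F_{\gamma'}$ with $\gamma'\in\Gamma_r$. Then $d(\mu+\rho)=r$, so $|v|=r$ and $z=\pr(\mu+\rho)$. The first equality implies $v\in W\gamma$, since the norm is strictly convex. The second implies $v=\gamma'$. Both $\gamma$ and $\gamma'$ are dominant, so they are equal. This proves (2).

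We prove (3) for all finite-dimensional $L_\ev$-modules $E$ whose weights lie in $Y=\gamma+F_\gamma-\rho$. Let $\nu\in X\cap Y$ be dominant for $L_\ev$, and let $H^0_L(\nu)$ be the corresponding $L_\ev$-module induced from $B\cap L_\ev$. Its weights lie in $Y$, by \eqref{eq:conv} for $W_L$ and because $\gamma+F_\gamma$ is convex and $W_L$-stable. It contains the simple module of highest weight $\nu$, and its other composition factors have smaller highest weights. Assertion (3) holds for the third term of a short exact sequence when it holds for the other two. By induction on highest weights, it is therefore enough to treat $E=H^0_L(\nu)$ and its parity shift.

If $\alpha$ is a simple root of $G_\ev$ which is not a root of $L_\ev$, then $(\alpha,\gamma)>0$. By Lemma~\ref{lem:convex}(3), the integer $\langle\nu+\rho,\alpha^\vee\rangle$ is positive. So $\nu$ is dominant for $G_\ev$. Kempf's vanishing theorem \cite[II.4.5]{J} for $L_\ev$ and $G_\ev$ now gives
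\[
\RInd_{Q_\ev}^{G_\ev}H^0_L(\nu)=H^0(\nu):=\Ind_B^{G_\ev}\nu .
\]
The highest level of $H^0(\nu)$ is $(\nu,\gamma)=c(\gamma)$. By Weyl's formula, $H^0(\nu)_{c(\gamma)}$ has the same character as $H^0_L(\nu)$. If the evaluation map $H^0(\nu)_{c(\gamma)}\to H^0_L(\nu)$ had a nonzero kernel, the kernel would contain a highest weight vector for $L_\ev$. As this vector lies in the highest level, it would be a highest weight vector for $G_\ev$. But the only such vectors in $H^0(\nu)$ are those of weight $\nu$ \cite[II.2.2]{J}, and evaluation is injective on them. So the evaluation map is injective, and hence bijective.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
The finiteness assertions were proved in Lemma~\ref{lem:tempered}.

(1) The functor $\nabla_0$ is fully faithful by definition. Let $\gamma\in\Gamma_r$ with $r>0$. By Propositions~\ref{prop:adjoint} and \ref{prop:key}, the functor $\nabla_\gamma:\cD_\gamma\to\cD_{\le r}$ is right adjoint to $\tp_\gamma$, and the counit is an isomorphism. Hence $\nabla_\gamma$ is fully faithful.

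Suppose that $\gamma'\ne\gamma$ and $|\gamma'|\le r$. Then $\nabla_{\gamma'}E'$ lies in $\cD_{\le r}$ and is killed by $\tp_\gamma$. This follows from Lemma~\ref{lem:kernel} if $|\gamma'|<r$, and from Proposition~\ref{prop:key}(2) if $|\gamma'|=r$. The adjunction gives $\Hom(\nabla_{\gamma'}E',\nabla_\gamma E)=0$.

For $M\in\cD_{\le r}$, complete the units of the adjunctions to a distinguished triangle
\begin{equation}\label{eq:triangle}
M'\longrightarrow M\longrightarrow\bigoplus_{\gamma\in\Gamma_r}\nabla_\gamma\tp_\gamma M\longrightarrow M'[1].
\end{equation}
By Proposition~\ref{prop:key}, we have $M'\in\cD_{\le r}$, and each $\tp_\gamma$ with $\gamma\in\Gamma_r$ turns the middle arrow into an isomorphism. So $M'\in\cD_{<r}$ by Lemma~\ref{lem:kernel}. The norm takes finitely many values below $r$, so after finitely many such steps we arrive in $\cD_{\le0}=\cD_0$. Thus the images of the $\nabla_\gamma$ generate $\cD(G)$.

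(2) For $\gamma=0$ we have $S(0,E)=E$, and these are the simple modules of norm zero. Let $\gamma\in\Gamma_r$ with $r>0$, let $E\in\cT_\gamma$ be simple, and put $N=H^0(\nabla_\gamma E)$. The complex $\nabla_\gamma E$ has no cohomology in negative degrees, so
\begin{equation}\label{eq:H0}
\Hom_G(M,N)=\Hom_{L_\gamma}(\tp_\gamma M,E)\qquad\text{for }M\in\cF_{\le r}.
\end{equation}
The top level functors are exact. By Proposition~\ref{prop:key} and Lemma~\ref{lem:kernel}, the higher cohomology of $\nabla_\gamma E$ lies in $\cF_{<r}$, and $N$ has exactly one composition factor $S$ outside $\cF_{<r}$, counted with multiplicity. This factor satisfies $\tp_\gamma S=E$ and $\tp_{\gamma'}S=0$ for the other $\gamma'\in\Gamma_r$. By \eqref{eq:H0}, no nonzero submodule of $N$ lies in $\cF_{<r}$. So $S$ is the socle of $N$. We have $\|S\|=|\gamma|$, and $S$ determines both $\gamma$ and $E$.

Conversely, let $M$ be simple with $\|M\|=r>0$. By Lemma~\ref{lem:kernel} there is $\gamma\in\Gamma_r$ with $\tp_\gamma M\neq0$. Let $E$ be a simple quotient of $\tp_\gamma M$. By \eqref{eq:H0}, $M$ embeds in $H^0(\nabla_\gamma E)$, and so $M\cong S(\gamma,E)$. The assertion about the remaining composition factors follows, because $\|S(\gamma',E')\|=|\gamma'|$.

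(3) By (2), the class of $\nabla_\gamma E$ is the class of $S(\gamma,E)$ plus a combination of classes of simple modules of smaller norm. There are finitely many of the latter, so we obtain a basis. Formula \eqref{eq:weyl} is contained in Lemma~\ref{lem:filtration}.
\end{proof}

\subsection{Gluing}
Replace $\Phi^+$, $\delta$ and $\gamma$ by their negatives. This changes $Z$ to $-Z$, $\rho$ to $-\rho$ and $Q_\gamma$ to the opposite parabolic subgroup $Q_{-\gamma}$. It changes each of $\cF_{\le r}$ and $\cT_\gamma$ to the category of dual modules. Hence the results above have dual versions for the functors
\[
\Delta_\gamma E=\bigl(\RInd_{Q_{-\gamma}}^GE^*\bigr)^*,\qquad E\in\cD_\gamma .
\]

\begin{proposition}\label{prop:glue}
For $r>0$, the functor $(\tp_\gamma):\cD_{\le r}\to\prod_{\gamma\in\Gamma_r}\cD_\gamma$ has kernel $\cD_{<r}$. It has fully faithful left and right adjoints $\bigoplus\Delta_\gamma$ and $\bigoplus\nabla_\gamma$, and so it defines a recollement. The standard $t$-structure on $\cD_{\le r}$ is glued from the standard $t$-structures on $\cD_{<r}$ and the $\cD_\gamma$. For simple $E\in\cT_\gamma$, the module $S(\gamma,E)$ is the image of the canonical map $H^0(\Delta_\gamma E)\to H^0(\nabla_\gamma E)$. For all $\gamma,\gamma'\in\Gamma$,
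\[
\Hom_{\cD(G)}(\Delta_\gamma E,\nabla_{\gamma'}E')=
\begin{cases}\Hom_{\cD(L_\gamma)}(E,E')&\text{if }\gamma=\gamma',\\0&\text{otherwise.}\end{cases}
\]
\end{proposition}

\begin{proof}
The recollement follows from Lemma~\ref{lem:kernel}, Propositions~\ref{prop:adjoint} and \ref{prop:key}, and the duals of these propositions. The inclusion of $\cD_{<r}$ and the functors $\tp_\gamma$ are $t$-exact, so the $t$-structure is the glued one \cite[1.4.10, 1.4.12]{BBD}. By duality, $S(\gamma,E)$ is the head of $H^0(\Delta_\gamma E)$. It is also the socle of $H^0(\nabla_\gamma E)$, where it has multiplicity one. The canonical map is nonzero on the top level, so its image is $S(\gamma,E)$. For the last formula, use the adjunction for whichever of $\gamma$ and $\gamma'$ has the larger norm.
\end{proof}

\section{Derived categories of the classical supergroups}\label{sec:classical}

In this section lattices carry their standard forms. The Levi subgroups of $P(n)$ are products of general linear supergroups and a smaller periplectic supergroup. For a product, the function $b$ is the sum of the corresponding functions of the factors, so temperedness can be checked on each factor separately. We begin with these factors.

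\subsection{Tempered modules over $GL(a|a')$ and $P(k)$}
Let $e_1,\dots,e_a,e'_1,\dots,e'_{a'}$ be the standard basis of the weight lattice of $GL(a|a')$. We write weights as $(x_1,\dots,x_a\,|\,y_1,\dots,y_{a'})$. The odd roots are $\pm(e_i-e_j')$. For $\xi=(s\,|\,t)$ we have
\[
2b(\xi)=\sum_{i,j}|s_i-t_j|-\sum_{i<j}|s_i-s_j|-\sum_{i<j}|t_i-t_j| .
\]

\begin{lemma}\label{lem:GL}
Let $a+a'\ge1$ and $\delta=(c+\theta,\dots,c+\theta\,|\,c-\theta,\dots,c-\theta)$, where $4\theta$ is an odd integer. Then $GL(a|a')$ has a nonzero $\delta$-tempered module exactly in the following cases:
\begin{enumerate}
\item $(a,a')=(1,0)$ and $c+\theta\in\ZZ$;
\item $(a,a')=(0,1)$ and $c-\theta\in\ZZ$;
\item $a=a'$ and $2c\in p\ZZ$.
\end{enumerate}
In each case there is one simple $\delta$-tempered module up to parity, and it is one-dimensional.
\end{lemma}

\begin{proof}
Suppose that $a'=0$. If $a\ge2$, then $b(e_1)<0$ and there are no tempered modules. If $a=1$, then $b=0$ and the only possible weight is $\delta$. The case $a=0$ is symmetric.

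Let $a,a'\ge1$, and let $\nu=(x\,|\,y)$ be a weight of a tempered module. Since $b(e_i+e_j')=0$, we have $x_i+y_j=2c$ for all $i,j$. So there is $u$ with $x_i=c+\theta+u$ and $y_j=c-\theta-u$ for all $i,j$. Taking $\xi=(1,\dots,1\,|\,1,\dots,1)$ gives $(a-a')u=0$. If $a\ne a'$, we get $x_1-y_1=2\theta\notin\ZZ$, a contradiction.

Thus $a=a'$. We have $2c=x_1+y_1\in\ZZ$ and $|u|\le b(e_1)=\frac12$. As $c+\theta\in\frac14+\frac12\ZZ$, exactly one such $u$ makes $\nu$ integral. So a tempered module has only one weight, and the odd root vectors act on it by zero. The bracket of the root vectors of weights $\pm(e_1-e_1')$ acts by $x_1+y_1=2c$, which must therefore vanish in $\kk$.

Conversely, if $2c\in p\ZZ$, then the character $\nu$ of the even part has a differential which vanishes on the brackets of odd elements. So it extends to $GL(a|a)$. To see that it is tempered, let $\xi=(s\,|\,t)$. Let $N(z)$ and $N'(z)$ be the numbers of the $s_i$ and of the $t_j$ which exceed $z$. Then
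\begin{align*}
2b(\xi)&=\int_{\mathbb R}\bigl(N(a-N')+N'(a-N)-N(a-N)-N'(a-N')\bigr)\,dz\\
&=\int_{\mathbb R}(N-N')^2\,dz\ \ge\ \Bigl|\int_{\mathbb R}(N-N')\,dz\Bigr|=\Bigl|\sum_is_i-\sum_jt_j\Bigr| .
\end{align*}
Since $(\nu-\delta,\xi)=u(\sum s_i-\sum t_j)$ and $|u|\le\frac12$, condition \eqref{eq:tempered} holds.
\end{proof}

The even part of $P(k)$ is $GL(k)$. If $V$ is its standard module, the odd part of the Lie superalgebra is $\Sym^2V\oplus\Lambda^2V^*$. The odd roots are $\varepsilon_i+\varepsilon_j$ for $i\le j$ and $-\varepsilon_i-\varepsilon_j$ for $i<j$. Hence
\[
b(\xi)=\sum_i|\xi_i|+\frac12\sum_{i<j}\bigl(|\xi_i+\xi_j|-|\xi_i-\xi_j|\bigr)
=\sum_i|\xi_i|+\sum_{i<j}\sgn(\xi_i\xi_j)\min(|\xi_i|,|\xi_j|).
\]
Brackets of odd elements have trace zero, so the character $\det$ extends to $P(k)$.

\begin{lemma}\label{lem:P}
Let $k\ge1$, $D\in\ZZ$ and $\delta=(D+\frac14,\dots,D+\frac14)$. Up to parity, the simple $\delta$-tempered $P(k)$-modules are $\det^D$ and $\det^{D+1}$.
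\end{lemma}

\begin{proof}
After twisting by a power of $\det$ we may assume that $D=0$. Let $E$ be simple and tempered. As $b(\varepsilon_i)=1$, all weights of $E$ lie in $\{0,1\}^k$. So the root vectors of weight $2\varepsilon_i$ act by zero. Their $GL(k)$-conjugates span $\Sym^2V$, which therefore acts by zero. The remaining odd root vectors decrease $\sum_i\nu_i$. Thus the weight spaces on which this sum is minimal form a submodule, which must be $E$, and the whole odd part acts by zero. The bracket of the root vectors of weights $\pm(\varepsilon_i+\varepsilon_j)$ acts on the weight $\nu$ by $\pm(\nu_i-\nu_j)$. Hence $\nu_i=\nu_j$ for all $i,j$, and $E$ is trivial or $\det$ up to parity.

Conversely, for $z>0$ let $N(z)$ and $N'(z)$ be the numbers of the $\xi_i$ with $\xi_i>z$ and with $\xi_i<-z$. Then
\[
b(\xi)=\frac12\int_0^\infty\bigl(N+N'+(N-N')^2\bigr)\,dz\ge\int_0^\infty|N-N'|\,dz\ge\Bigl|\sum_i\xi_i\Bigr| .
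\]
So $\det^j$ is tempered whenever $|j-\frac14|\le1$.
\end{proof}

\subsection{Extensions between tempered modules}
In characteristic zero the next computation is one of relative Lie superalgebra cohomology, as in \cite{BKN}.

\begin{proposition}\label{prop:ext}
Let $L$ be the product of a torus, of $P(k)$ with $k\ge0$, and of supergroups $GL(a_t|a_t)$. On each factor choose $\delta$ as in Lemma~\ref{lem:GL} or Lemma~\ref{lem:P}, in such a way that nonzero tempered modules exist. Then the category of complexes in $\cD(L)$ with $\delta$-tempered cohomology is equivalent to $\Perf(A_k\otimes\bigotimes_tC_{a_t})$.
\end{proposition}

\begin{proof}
By the two lemmas, the simple tempered modules are characters $\chi$, up to parity. There are two of them if $k>0$ and one otherwise. Consider the graded algebra
\[
A=\bigoplus_{\chi,\chi'}\bigl(\Sym(\fl_{\bar1}^*)\otimes\chi'\chi^{-1}\bigr)^{L_\ev}.
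\]
The $L_\ev$-module $\Sym(\fl_{\bar1}^*)$ has a good filtration in each degree. Indeed, this holds for the symmetric algebras of $V\otimes V'$, $\Sym^2V$ and $\Lambda^2V$ by \cite{ABW,Bo}, and good filtrations are preserved by tensor products \cite[II.4.21]{J}. By \cite[II.4.13]{J}, the modules $\Sym^j(\fl_{\bar1}^*)\otimes\chi'\chi^{-1}$ have no higher $L_\ev$-cohomology, and the dimensions of their invariants are the same as in characteristic zero.

We compute $A$ one factor at a time, viewing an odd element as a pair of matrices $(M_1,M_2)$. For $GL(a|a)$, Cauchy's formula shows that the invariants have a basis indexed by the partitions $\lambda$ with at most $a$ parts, in degrees $2|\lambda|$. The coefficients of the characteristic polynomial of $M_1M_2$ are algebraically independent invariants of degrees $2,4,\dots,2a$. So they generate, and we obtain $C_a$.

For $P(k)$ the matrix $M_1$ is symmetric and $M_2$ is antisymmetric. Put $r=\lfloor k/2\rfloor$. In characteristic zero, $\Sym(\Sym^2V^*)$ is the sum of the duals of the Schur modules $V_\lambda$ for $\lambda$ with even rows, and $\Sym(\Lambda^2V)$ is the sum of the $V_\mu$ for $\mu$ with even columns. The degrees are $|\lambda|/2$ and $|\mu|/2$. Semi-invariants of weight $\det^j$ correspond to the pairs with $\mu=\lambda+(j,\dots,j)$. For $j=0$ we get the partitions with even rows and even columns, and their generating function is the Hilbert series of $R_r$. Let $u_i$ be the coefficient of degree $4i$ in the characteristic polynomial of $M_1M_2$. Taking $M_1=1$ and $M_2$ block diagonal shows that $u_1,\dots,u_r$ are algebraically independent. So the ring of invariants is $R_r$.

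If $k$ is odd there are no pairs with $j=\pm1$. If $k=2r$, the generating functions for $j=1$ and $j=-1$ are those for $j=0$, shifted in degree by $r$ and $3r$. The corresponding $R_r$-modules of semi-invariants are therefore freely generated by $f=\Pf(M_2)$ and $g=\Pf(M_2)\det(M_1)$. As $fg=\det(M_1M_2)=u_r$, we obtain $A_k$. Altogether $A=A_k\otimes\bigotimes_tC_{a_t}$. Note that for fixed $\chi$ and $\chi'$ all the degrees which occur have the same parity.

By \cite[Theorem 4.5]{M1}, the quotient $L/L_\ev$ is the spectrum of an exterior algebra. Its de Rham complex $\Omega$ is thus a Koszul complex, and it resolves $\kk$ in every characteristic. It is a dg algebra with an action of $L$, and $\Omega^j=\Ind_{L_\ev}^L\Sym^j(\fl_{\bar1}^*)$. Let $M$ be the direct sum of the characters $\chi$. By Shapiro's lemma and the vanishing above, the groups $\Ext^\bullet_L(M,M\oplus\Pi M)$ are computed by the complex of all $L$-homomorphisms, even and odd, from $M$ to $\Omega\otimes M$. This complex is $A$, and its differential vanishes by the parity of the degrees.

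Multiplication by semi-invariant forms now makes $\Omega\otimes M$ a dg $A$-module in the category of $L$-modules. The functor $N\mapsto N\otimes^{\mathbb L}_A(\Omega\otimes M)$ sends $A$ to a resolution of $M$, and it is bijective on morphisms between shifts of $A$ and $\Pi A$. So it is an equivalence from $\Perf A$ to the thick subcategory of $\cD(L)$ generated by $M$ and $\Pi M$. This subcategory consists of the complexes with tempered cohomology.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:P}}\label{sub:proofP}

\begin{proof}
Let $\gamma\in\mathbb Q^n$ be dominant, with $k$ coordinates equal to zero. For $c>0$, let $a=a(c)$ and $a'=a'(c)$ be the numbers of coordinates equal to $c$ and to $-c$. Then
\[
L_\gamma=P(k)\times\prod_{c>0}GL(a(c)|a'(c)).
\]
Under this identification, a weight $\nu$ restricts to the factor indexed by $c$ as $(\nu_i\,|\,-\nu_j)$, where $\gamma_i=c$ and $\gamma_j=-c$. By \eqref{eq:center}, the $i$-th coordinate of $\delta_\gamma$ is
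\[
\gamma_i+\frac14+\sgn\gamma_i+\frac12\sum_{j\ne i}\bigl(\sgn(\gamma_i+\gamma_j)-\sgn(\gamma_i-\gamma_j)\bigr).
\]
The $j$-th term of the sum is $2\sgn\gamma_j$, $\sgn\gamma_j$ or $0$, according as $|\gamma_j|$ is greater than, equal to or less than $|\gamma_i|$. For $c\ge0$ put $D(c)=\sum_{|\gamma_j|>c}\sgn\gamma_j$. On $P(k)$, every coordinate of $\delta_\gamma$ is then $D(0)+\frac14$. On the factor indexed by $c>0$ its coordinates are
\[
\bigl(c+\tfrac12+\theta\,\big|\,c+\tfrac12-\theta\bigr),\qquad\text{where }\theta=\tfrac14+D(c)+\tfrac12(a-a').
\]
By Lemmas~\ref{lem:GL} and \ref{lem:P}, we have $\gamma\in\Gamma$ if and only if each $c>0$ with $a+a'>0$ is of one of the following types:
\begin{enumerate}
\item $(a,a')=(1,0)$ and $c=(2j-1)/4$ with $j\ge2$ even;
\item $(a,a')=(0,1)$ and $c=(2j-1)/4$ with $j\ge1$ odd;
\item $p>0$, $a=a'$ and $c=(pt-1)/2$ with $t\ge1$ an integer.
\end{enumerate}
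The three sets of values of $c$ are disjoint. Let the parts of $\kappa$ be the integers $j$ which occur in (1) and (2). Let $\pi$ contain each $t$ occurring in (3) with multiplicity $a$. A dominant $\gamma$ is determined by the multiset of its coordinates, so this gives the required bijection. The simple objects of $\cT_\gamma$ are given by the two lemmas, and $\cD_\gamma$ by Proposition~\ref{prop:ext}.
\end{proof}

\subsection{The Grothendieck ring of $P(n)$}\label{sub:ring}
Let $\kk=\mathbb C$. By \cite{IRS}, the ring of supercharacters of $P(n)$ is the ring $J_n$ of those $f\in\ZZ[x_1^{\pm1},\dots,x_n^{\pm1}]^{S_n}$ for which $f|_{x_{n-1}=x_n^{-1}=z}$ does not depend on $z$. This substitution is the Duflo--Serganova homomorphism $ds_n:J_n\to J_{n-2}$.

Let $\kappa=(\kappa_1>\dots>\kappa_l)$ be a strict partition with $l\le n$ parts, and let $e\in\{0,1\}$. Put $s_i=(-1)^{\kappa_i}$ and $D_i=s_1+\dots+s_{i-1}$. Define $\mu\in\ZZ^n$ by
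\[
\mu_i=\begin{cases}
D_i+\kappa_i/2+1&\text{if }i\le l\text{ and }\kappa_i\text{ is even},\\
D_i-(\kappa_i+1)/2&\text{if }i\le l\text{ and }\kappa_i\text{ is odd},\\
D_{l+1}+e&\text{if }i>l.
\end{cases}
\]
Let $S_{n-l}$ permute the last $n-l$ variables, and set
\[
\mathcal E^{(n)}_{\kappa,e}=\sum_{w\in S_n/S_{n-l}}w\Biggl(x^\mu\prod_{\substack{i\le l\\ \kappa_i\text{ even}}}(1-x_i^{-2})\prod_{i\le l}\ \prod_{j>i}\frac{1-(x_ix_j)^{-s_i}}{1-(x_j/x_i)^{s_i}}\Biggr).
\]
This does not depend on $e$ when $l=n$.

\begin{corollary}
The elements $\mathcal E^{(n)}_{\kappa,e}$, where we take $e=0$ if $\ell(\kappa)=n$, form a $\ZZ$-basis of $J_n$. For $n\ge2$,
\[
ds_n\bigl(\mathcal E^{(n)}_{\kappa,e}\bigr)=\begin{cases}\mathcal E^{(n-2)}_{\kappa,e}&\text{if }\ell(\kappa)\le n-2,\\0&\text{otherwise.}\end{cases}
\]
\end{corollary}

\begin{proof}
Let $\gamma$ correspond to $\kappa$, and reorder its coordinates by decreasing absolute value. By Section~\ref{sub:proofP}, the weights $\mu$ for $e=0,1$ are the weights of the simple objects of $\cT_\gamma$. Summing \eqref{eq:weyl} first over $W_L=S_{n-l}$ gives $\mathcal E^{(n)}_{\kappa,e}$. So the first assertion follows from Theorem~\ref{thm:main}(3).

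Now substitute $x_{n-1}=x_n^{-1}=z$; no denominator vanishes. A term in which $x_{n-1}$ or $x_n$ is one of the first $l$ variables contains the factor $1-(x_{n-1}x_n)^{\pm1}$, and it becomes zero. In each remaining term, $z$ cancels from the monomial. For every $i\le l$, the two fractions which involve $x_{n-1}$ and $x_n$ also cancel each other. What is left is $\mathcal E^{(n-2)}_{\kappa,e}$.
\end{proof}

In particular, this exhibits explicit preimages for the surjectivity of $ds_n$, which is the main step of \cite{IRS}.

\subsection{The general linear, orthosymplectic and queer supergroups}\label{sub:other}

\begin{proposition}
Let $G=GL(m|n)$ and $\delta=(\frac14,\dots,\frac14\,|\,-\frac14,\dots,-\frac14)$. For $\gamma\in\Gamma$, the Levi subgroup $L_\gamma$ is the product of a torus and of supergroups $GL(a_t|a_t)$, with at most one factor of the second kind if $p=0$. Up to parity, $\cT_\gamma$ has one simple object, which is one-dimensional. Moreover $\cD_\gamma\simeq\Perf(\bigotimes_tC_{a_t})$.
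\end{proposition}

\begin{proof}
Write $\gamma=(\gamma_1,\dots,\gamma_m\,|\,\gamma'_1,\dots,\gamma'_n)$. Each value $c$ of the coordinates gives a factor $GL(a|a')$ of $L_\gamma$. On this factor, $\delta_\gamma$ has coordinates $(c+\theta\,|\,c-\theta)$ with
\[
\theta=\frac14+\frac12\sum_j\sgn(c-\gamma_j')-\frac12\sum_i\sgn(c-\gamma_i).
\]
As $4\theta$ is odd, Lemma~\ref{lem:GL} and Proposition~\ref{prop:ext} apply. If $p=0$, case (3) of the lemma occurs only for $c=0$.
\end{proof}

\begin{proposition}
Let $G$ be $SOSp(m|2n)$ or $Q(n)$, let $\delta=0$, and let $\gamma\in\Gamma$. The derived subgroup of $(L_\gamma)_\ev$ acts trivially on every module in $\cT_\gamma$. If $G=SOSp(m|2n)$ and $E\in\cT_\gamma$ is simple, then $\nabla_\gamma E=\RInd_{Q'}^G\chi$ for a one-dimensional module $\chi$ over a parabolic subgroup $Q'$.
\end{proposition}

\begin{proof}
Let $b$ denote the function \eqref{eq:tempered} for $L=L_\gamma$, and suppose that $b(\xi)\le0$. Then every weight $\nu$ occurring in $\cT_\gamma$ satisfies $(\nu,\xi)=(\delta_\gamma,\xi)$. Applying this to $s_\alpha\nu$ as well, we get $(\nu,\alpha)=0$ for each root $\alpha$ of $L_\ev$ with $(\alpha,\xi)\ne0$. The set of weights is $W_L$-stable, so every simple factor of $L_\ev$ whose roots are not all orthogonal to $\xi$ acts trivially.

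The factors of $L$ are of the form $Q(a)$, $GL(a|a')$ or $SOSp(m'|2n')$. For $Q(a)$ and for purely even factors we have $b\le0$ identically. For $GL(a|a')$ with $a,a'\ge1$, we have seen that $b(e_1+e_1')=0$. For $SOSp(m'|2n')$ with $m'\ge2$ and $n'\ge1$, let $e_1$ and $e_1'$ be the first basis vectors for the orthogonal and symplectic parts. The sums of $|(\alpha,e_1+e_1')|$ over the even roots and over the odd roots both equal $2(m'+2n'-2)$, so again $b(e_1+e_1')=0$. For $SOSp(1|2n')$ with $n'\ge1$ we have $b(e_1')=\frac12-n'<0$. In each case every simple factor of the even part is covered, and the first assertion follows.

Let $G=SOSp(m|2n)$ and let $E\in\cT_\gamma$ be simple. All weights of $E$ are $W_L$-invariant. The only $W_L$-invariant odd roots of $L$ are those of its factors $GL(1|1)$, so all other odd root vectors act by zero. Hence $E$ is the outer tensor product of a character with two-dimensional simple modules over some of the factors $GL(1|1)$. By Frobenius reciprocity, each of the latter is induced from a character of a Borel subgroup of $GL(1|1)$, and this induction is exact. Let $Q'\subseteq Q_\gamma$ be the preimage of these Borel subgroups. Then $E=\RInd_{Q'}^{Q_\gamma}\chi$ for a one-dimensional module $\chi$, and the claim follows by transitivity of induction.
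\end{proof}

\end{document}
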